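\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,a4wide,tikz}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defin}[prop]{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Mordell-Weil ranks in class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

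\noindent\textbf{Abstract.}
We show that the Mordell-Weil theorem fails over Hilbert class field towers. Every elliptic curve over $\Q$, and more generally every non-zero quotient of $J_0(N)$, has infinite rank over the Hilbert class field tower of a positive proportion of imaginary quadratic fields. Along a sequence of finite subextensions, the rank is at least a fixed power of the degree. The results are unconditional. The points come from Shimura curves over totally real fields of growing degree, and their independence follows from a $p$-adic count that does not involve the degree of the modular parametrization.

\begin{center}---------\end{center}

\begin{center}\textbf{Rangs de Mordell-Weil dans les tours de corps de classes.}\end{center}

\noindent\textbf{R\'esum\'e.}
On montre que le th\'eor\`eme de Mordell-Weil est en d\'efaut sur les tours de corps de classes de Hilbert. Toute courbe elliptique sur $\Q$, et plus g\'en\'eralement tout quotient non nul de $J_0(N)$, est de rang infini sur la tour de Hilbert d'une proportion positive de corps quadratiques imaginaires. Le long d'une suite de sous-extensions finies, le rang est minor\'e par une puissance fixe du degr\'e. Ces r\'esultats sont inconditionnels.

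\begin{center}---------\end{center}

\section{Introduction}

For a number field $K$ we write $\Delta_K$ for the discriminant, $h_K$ for the class number, $H_K$ for the Hilbert class field and $\rd(K)=|\Delta_K|^{1/[K:\Q]}$ for the root discriminant. The absolute norm of an ideal $\fm$ of $\cO_K$ is $\cN(\fm)$, and $\tau(\fm)$ is the number of ideals dividing $\fm$. Put $K_0=K$ and $K_{i+1}=H_{K_i}$. The union $K_\infty$ of the $K_i$ is the Hilbert class field tower of $K$. The root discriminant is constant along the tower, which can be infinite by the theorem of Golod and Shafarevich \cite{GoSh}.

Let $A$ be an abelian variety over $K$. Since Mazur's work \cite{Maz72}, it has been a basic problem to decide over which infinite extensions of $K$ the points of $A$ still form a finitely generated group. This article deals with unramified extensions: does the rank of $A$ stay bounded in $K_\infty/K$? We prove that it need not.

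\begin{thm}\label{main}
There is a positive fundamental discriminant $d_0$ with the following property. Let $A/\Q$ be a non-zero quotient of $J_0(N)$. Consider the negative fundamental discriminants $D$, coprime to $d_0$, such that every prime factor of $N$ splits in $\Q(\sqrt D)$. For all but finitely many of them, $A$ has infinite rank over the Hilbert class field tower of $K=\Q(\sqrt{d_0D})$. More precisely, there are number fields $K\subset L\subset K_\infty$ of arbitrarily large degree such that
$$\rank A(L)\geq [L:\Q]^{\delta},\qquad\text{where}\quad \delta=\frac{\log 2}{18\log(12d_0|D|)}.$$
\end{thm}

For $d_0$ one may take the discriminant of any real quadratic field whose class group has $3$-rank at least $5$. The exponent $\delta$ is surely far from the truth. The polynomial shape is the right one, since descent bounds the rank in $K_\infty/K$ by a polynomial in the degree (see Theorem 5.1 of \cite{Rem}). The theorem also shows that $\rank A(L)$ cannot be bounded in terms of $A$ and $\rd(L)$ alone.

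Earlier results on class field towers concern Selmer groups. Under suitable hypotheses, Murty and Ouyang \cite{MuOu} and Lim and Murty \cite{LiMu} proved that their $p$-ranks are unbounded in such towers. Mazur and Rubin \cite{MaRu} obtained lower bounds for Selmer coranks in non-abelian $p$-extensions. These methods do not separate rational points from the Tate-Shafarevich group. Points of infinite order are known in abundance over anticyclotomic towers, by Cornut and Vatsal \cite{Cor,Vat,CoVa07}, but there the root discriminant tends to infinity. As far as we know, no abelian variety was known to have infinite rank over a tower of number fields of bounded root discriminant.

Every elliptic curve over $\Q$ is a quotient of some $J_0(N)$ by \cite{BCDT}. In this case we get the structure of the whole group.

\begin{cor}\label{elliptic}
Let $E$ be an elliptic curve over $\Q$. For a set of imaginary quadratic fields $K$ of positive lower density, the group $E(K_\infty)$ is the direct sum of a finite group and a free abelian group of countably infinite rank.
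\end{cor}

Theorem \ref{main} rests on the following inequality at finite level, where the dependence on the totally real field is explicit. Modularity over $F$ is meant in the sense of Definition \ref{modular}.

\begin{thm}\label{finite}
Let $F$ be a totally real field of odd degree $n\geq3$, and let $A/\Q$ be a quotient of $J_0(N)$ which is modular over $F$. Let $\fm$ be a non-zero ideal of $\cO_F$. Let $k$ be an imaginary quadratic field in which every prime factor of $N\cN(\fm)$ splits, let $\ell\nmid\Delta_F$ be a prime inert in $k$, and put $M=kF$. If
\begin{equation}\label{criterion}
\frac{h_M}{h_F}>16\,\Delta_F^{5/2}\,(2N\ell)^{2n}\,\cN(\fm)^2,
\end{equation}
then $\rank A(H_M)\geq\tau(\fm)$.
\end{thm}

The closest earlier statement we know is due to Templier \cite{Tem}, who bounds from below the rank of an elliptic curve over Hilbert class fields of imaginary quadratic fields. Buium and Poonen \cite{BuPo} study relations among Heegner points by $p$-adic methods. In those works the modular curve is fixed and the discriminant grows. Here $k$ is fixed, while $F$ and the Shimura curve vary, and we have no useful bound for the degree of the map from this curve to $A$. We do without one by applying Coleman's count of zeros of $p$-adic integrals \cite{Col}. It bounds the number of local points in a fibre of the map in terms of the genus and the residue field only.

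Section \ref{def} collects the definitions and the facts we need on Shimura curves. Theorem \ref{finite} is proved in section \ref{lower}. In section \ref{tower} we build totally real fields to which it applies, and in section \ref{proofs} we deduce Theorem \ref{main} and Corollary \ref{elliptic}. Section \ref{conclusion} compares the construction with the anticyclotomic one.

\section{Definitions}\label{def}

For a number field $F$, we denote by $R_F$ the regulator, by $h_F^+$ the narrow class number and by $\kappa_F$ the residue of $\zeta_F$ at $1$. A hat indicates tensor product with $\widehat\Z$.

\subsection{Class numbers and regulators}

Let $F$ have degree $n$. Every ideal class contains an integral ideal of norm at most $|\Delta_F|^{1/2}$, and there are at most $x^2\zeta_F(2)$ integral ideals of norm at most $x$. Hence
\begin{equation}\label{h}
h_F\leq\zeta(2)^n|\Delta_F|\qquad\text{and}\qquad h_F^+\leq2^nh_F\leq4^n|\Delta_F|.
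\end{equation}
Suppose that $F$ is totally real. In Hecke's integral representation of $\zeta_F$ (\cite{Lang}, Chapter XIII), all terms are positive for real $s>1$. Keeping only the polar term gives
$$\Delta_F^{s/2}\pi^{-ns/2}\Gamma(s/2)^n\zeta_F(s)\geq\frac{2^{n-1}h_FR_F}{s(s-1)}.$$
At $s=2$ this yields
\begin{equation}\label{hR}
h_FR_F\leq4\Delta_F.
\end{equation}

\subsection{Modularity}

Let $F$ be totally real of odd degree. Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over $F$, of parallel weight $2$ and with trivial central character. For a prime $\lambda$ and an isomorphism $\mathbb C\simeq\overline\Q_\lambda$, let $\rho_\pi$ be the associated two-dimensional Galois representation, normalized so that its determinant is the inverse of the cyclotomic character. By \cite{Car86b}, the conductors of $\pi$ and $\rho_\pi$ agree away from $\lambda$.

\begin{defin}\label{modular}
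A quotient $A/\Q$ of $J_0(N)$ is \emph{modular over $F$} if there is such a $\pi$, of conductor dividing $N\cO_F$, for which $\rho_\pi$ is a direct summand of the $\Gal(\overline\Q/F)$-module $H^1(A_{\overline\Q},\overline\Q_\lambda)$ for some $\lambda$.
\end{defin}

\subsection{Shimura curves}

Let $F\subset\mathbb R$ be totally real of odd degree $n\geq3$. As $n-1$ is even, there is a quaternion algebra $B/F$ ramified exactly at the $n-1$ other real places. Identify $\widehat B$ with $M_2(\widehat F)$. For a non-zero ideal $\fa$ of $\cO_F$, let $U=U_0(\fa)\subset\GL_2(\widehat\cO_F)$ be the group of matrices that are upper triangular modulo $\fa$.

\begin{defin}
The Shimura curve $X=X_0(\fa)$ is the canonical model over $F$ of the compact Riemann surface
$$B^\times\backslash\big((\mathbb C\smallsetminus\mathbb R)\times\widehat B^\times\big)/\widehat F^\times U.$$
The class of a pair $(z,b)$ is denoted by $[z,b]$.
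\end{defin}

We use four standard properties, for which we refer to \cite{Car86a}, \cite{Car86b}, \cite{Zha} and section 3 of \cite{CoVa05}.

\begin{enumerate}
\item[(S1)] The curve $X$ is smooth, projective and connected. Its field of constants $F'$ is abelian over $F$ and unramified at finite places, so $[F':F]\leq h_F^+$.
\item[(S2)] The curve $X$ has a smooth proper model at every prime of $F$ not dividing $\fa$.
\item[(S3)] Let $M\subset B$ be a CM extension of $F$, and let $z$ be the point of the upper half-plane fixed by $M^\times$. Every point $[z,b]$ is defined over the maximal abelian extension of $M$. With a suitable normalization of the Artin map, the symbol of $t\in\widehat M^\times$ sends $[z,b]$ to $[z,tb]$.
\item[(S4)] For every $\pi$ as above, with finite part $\pi_{\rm fin}$, the representation $\rho_\pi$ occurs in $H^1(X\otimes_F\overline\Q,\overline\Q_\lambda)$ with multiplicity at least $\dim\pi_{\rm fin}^{U}$.
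\end{enumerate}

Property (S4) incorporates the Jacquet-Langlands correspondence, which imposes no condition on $\pi_{\rm fin}$ because $B$ is split at all finite places.

\begin{lem}\label{genus}
The genus $g$ of $X/F'$ satisfies $g\leq2\Delta_F^{3/2}\cN(\fa)^2$.
\end{lem}

\begin{proof}
A connected component of $X(\mathbb C)$ is the quotient of the upper half-plane by a Fuchsian group containing the image of the norm one units of an Eichler order of level $\fa$. By the volume formula (\cite{Voi}, Chapter 39), its hyperbolic area is at most
$$\frac{8\pi\,\zeta_F(2)\,\Delta_F^{3/2}}{(4\pi^2)^n}\,\cN(\fa)\prod_{\fp\mid\fa}\Big(1+\frac1{\cN(\fp)}\Big)\leq\frac{8\pi}{24^n}\,\Delta_F^{3/2}\cN(\fa)^2.$$
By the Gauss-Bonnet formula this area is at least $4\pi(g-1)$, and the lemma follows.
\end{proof}

\section{A lower bound for the rank}\label{lower}

We first bound the number of local points in a fibre of a map from a curve to an abelian variety. We then compare this bound with the size of the Galois orbit of a CM point.

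\subsection{Local points in a fibre}

The next lemma is proved by Coleman's method \cite{Col}. We give the argument because our residue characteristic will be much smaller than the genus.

\begin{lem}\label{fibre}
Let $\mathcal K$ be a finite unramified extension of $\Q_\ell$ with residue field $\mathbb F_Q$. Let $C/\mathcal K$ be a smooth projective geometrically connected curve of genus $g$ and let $A/\mathcal K$ be an abelian variety, both with good reduction. For every non-constant morphism $\psi:C\to A$ over $\mathcal K$,
$$\#\{y\in C(\mathcal K)\mid\psi(y)=0\}\leq8gQ.$$
\end{lem}

\begin{proof}
Let $\cO$ be the ring of integers of $\mathcal K$, let $v$ be the valuation with $v(\ell)=1$, and let $\mathcal C/\cO$ be a smooth proper model of $C$. As $\psi$ is not constant, there is an invariant differential $\omega$ on $A$ with $\eta=\psi^*\omega\neq0$. In particular $g\geq1$. After scaling $\omega$, the form $\eta$ is regular on $\mathcal C$ and has non-zero reduction $\overline\eta$.

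Let $y_0\in C(\mathcal K)$ satisfy $\psi(y_0)=0$, and let $\nu$ be the order of $\overline\eta$ at the reduction of $y_0$. A local parameter $t$ along the section $y_0$ identifies the $\mathcal K$-points of its residue disc with $\ell\cO$. We have
$$\eta=\sum_{i\geq1}a_it^{i-1}\,dt,\qquad a_i\in\cO,\quad a_{\nu+1}\in\cO^\times.$$
By the N\'eron mapping property $\psi$ extends to $\mathcal C$, so it maps this disc into the formal group of $A$. The composite of $\psi$ with the formal logarithm attached to $\omega$ is the series $\sum_{i\geq1}a_it^i/i$. Thus every zero of $\psi$ in the disc gives a zero $u\in\cO$ of
$$\sum_{i\geq1}\frac{a_i\ell^i}{i}\,u^i.$$
The coefficient of index $\nu+1$ has valuation at most $\nu+1$. Since $v(i)\leq i/2$, the coefficient of index $i$ has valuation at least $i/2$, which exceeds $\nu+1$ when $i>2\nu+2$. By Strassmann's theorem the series has at most $2\nu+2$ zeros in $\cO$.

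Now sum over the residue discs. The divisor of $\overline\eta$ has degree $2g-2$, and the Weil bound gives at most $Q+1+2g\sqrt Q$ discs. So $\psi$ has at most
$$2(2g-2)+2(Q+1+2g\sqrt Q)\leq8gQ$$
zeros in $C(\mathcal K)$.
\end{proof}

\subsection{Independence of Heegner points}

\begin{proof}[Proof of Theorem \ref{finite}]
There are four steps. In Step 1 we raise the level to obtain many independent maps from a Shimura curve to $A$. In Step 2 we find a CM point with a large Galois orbit, and in Step 3 we place this orbit in a small local field. In Step 4 we evaluate all the maps at the CM point, as in the method of Dem'janenko and Manin \cite{Man}, with Lemma \ref{fibre} in place of their height argument.

\medskip
\emph{Step 1}. Let $\pi$ be as in Definition \ref{modular} and let $\fn$ be its conductor. Put $\fa=\fn\fm$, $U=U_0(\fa)$ and $X=X_0(\fa)$. Let $J$ be the jacobian of the geometrically connected curve $X/F'$, and $g$ its dimension.

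By Casselman's theorem \cite{Cas},
$$\dim\pi_{\rm fin}^U=\prod_\fp\big(1+\mathrm{ord}_\fp(\fm)\big)=\tau(\fm).$$
The $\Gal(\overline\Q/F)$-module $H^1(X\otimes_F\overline\Q,\overline\Q_\lambda)$ is induced from the $\Gal(\overline\Q/F')$-module $H^1(J_{\overline\Q},\overline\Q_\lambda)$. By (S4) and Frobenius reciprocity, the space of $\Gal(\overline\Q/F')$-equivariant maps
$$H^1(A_{\overline\Q},\overline\Q_\lambda)\longrightarrow H^1(J_{\overline\Q},\overline\Q_\lambda)$$
has dimension at least $\tau(\fm)$. Faltings' theorem \cite{Fal} then gives
\begin{equation}\label{hom}
\rank\Hom_{F'}(J,A)\geq\tau(\fm).
\end{equation}
As $\cN(\fn)\leq N^n$, Lemma \ref{genus} gives
\begin{equation}\label{g}
g\leq2\Delta_F^{3/2}N^{2n}\cN(\fm)^2.
\end{equation}

\medskip
\emph{Step 2}. The field $M$ is totally imaginary and $B$ ramifies only at real places, so we may fix an $F$-embedding $M\subset B$. Let $z$ be as in (S3). Its stabilizer in $B^\times$ is $M^\times$.

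For each prime $\fp$ of $F$, choose a basis of $\cO_M\otimes_{\cO_F}\cO_{F_\fp}$ over $\cO_{F_\fp}$. If $\fp$ divides $\fa$, then $\fp$ splits in $M$, and we take the basis formed by the two primitive idempotents. The regular representation embeds $M\otimes_FF_\fp$ in $M_2(F_\fp)$, and the preimage of $U_\fp$ is the unit group of $\cO_M\otimes_{\cO_F}\cO_{F_\fp}$. For almost all $\fp$ the fixed embedding $M\subset B$ already has this property. The Skolem-Noether theorem at the remaining primes provides $b\in\widehat B^\times$ such that
$$\widehat M^\times\cap bUb^{-1}=\widehat\cO_M^\times.$$

Put $x=[z,b]$. For $t\in\widehat M^\times$, we have $[z,tb]=[z,b]$ if and only if $t\in M^\times\widehat F^\times bUb^{-1}$, that is, if and only if $t\in M^\times\widehat F^\times\widehat\cO_M^\times$. By (S3), the field $H=M(x)$ is therefore the subfield of $H_M$ with
\begin{equation}\label{class}
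\Gal(H/M)\simeq\widehat M^\times/M^\times\widehat F^\times\widehat\cO_M^\times.
\end{equation}
This is the class group of $M$ modulo the classes coming from $F$, so $[H:M]\geq h_M/h_F$.

The point $x$ determines an embedding $F'\subset H$, through which it is a point of the curve $X/F'$. Let $\Sigma$ be its orbit under $\Gal(H/MF')$. It consists of $H$-points of $X/F'$. By (S1) and (\ref{h}),
\begin{equation}\label{orbit}
\#\Sigma=[H:MF']\geq\frac{h_M}{h_Fh_F^+}\geq\frac1{4^n\Delta_F}\cdot\frac{h_M}{h_F}.
\end{equation}

\medskip
\emph{Step 3}. As $n$ is odd, some prime $\fl$ of $F$ above $\ell$ has odd residue degree. As $\ell$ is inert in $k$, the prime $\fl$ is inert in $M$. The completion $\mathcal K$ of $M$ at $\fl\cO_M$ is unramified over $\Q_\ell$, and its residue field has $Q\leq\ell^{2n}$ elements.

The ideal $\fl\cO_M$ comes from $F$, so by (\ref{class}) it splits completely in $H$. We may thus embed $H$ in $\mathcal K$ over $M$. Then $\Sigma$ is a set of $\mathcal K$-points of $C=X\otimes_{F'}\mathcal K$. The prime $\ell$ does not divide $N\cN(\fm)$, because it does not split in $k$. Hence $A$ has good reduction over $\mathcal K$, and so does $C$ by (S2).

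Combining (\ref{orbit}), (\ref{criterion}) and (\ref{g}), we obtain
\begin{equation}\label{many}
\#\Sigma>16\,\Delta_F^{3/2}N^{2n}\ell^{2n}\cN(\fm)^2\geq8gQ.
\end{equation}

\medskip
\emph{Step 4}. Fix a divisor $\xi$ on $X/F'$ of degree $e>0$. For $\varphi\in\Hom_{F'}(J,A)$, define a morphism $\psi_\varphi:X\to A$ over $F'$ by $\psi_\varphi(y)=\varphi(ey-\xi)$. The classes $e(y-y')$ generate $J(\overline\Q)$, so $\psi_\varphi$ is non-constant whenever $\varphi\neq0$. Consider the group homomorphism
$$\Hom_{F'}(J,A)\longrightarrow A(H),\qquad\varphi\longmapsto\psi_\varphi(x).$$
Let $\varphi$ be in its kernel. As $\psi_\varphi$ is defined over $F'$, it vanishes on all of $\Sigma$. By (\ref{many}) and Lemma \ref{fibre} it is constant, so $\varphi=0$. The homomorphism is therefore injective. Since $H\subset H_M$, the theorem follows from (\ref{hom}).
\end{proof}

\section{A totally real tower}\label{tower}

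When $\rd(F)$ is bounded and $\fm=p\cO_F$ for a fixed prime $p$, the right side of (\ref{criterion}) is at most exponential in $n$. We now construct such fields with $\tau(p\cO_F)$ large, check modularity over them, and bound the left side from below.

\subsection{Construction}

Quer \cite{Que} exhibited imaginary quadratic fields whose class group has $3$-rank $6$. By Scholz's reflection theorem \cite{Sch}, passing to the mirror real quadratic field lowers the $3$-rank by at most one. We may thus fix a real quadratic field $F_0$ whose class group has $3$-rank $d\geq5$. Let $d_0$ be its discriminant.

\begin{lem}\label{fields}
Let $p$ be a prime. There are totally real fields $F$, of arbitrarily large degree $n$ equal to a power of $3$, such that
\begin{enumerate}
\item the field $\widetilde F=FF_0$ is Galois over $\Q$ and is an unramified $3$-extension of $F_0$;
\item $\Delta_F\leq d_0^{n/2}$, and every prime factor of $\Delta_F$ divides $d_0$;
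\item $\tau(p\cO_F)\geq2^{n/18}$.
\end{enumerate}
\end{lem}

\begin{proof}
We cut a tower by powers of Frobenius elements, following Hajir, Maire and Ramakrishna \cite{HMR}. Let $G$ be the Galois group of the maximal unramified pro-$3$ extension of $F_0$. It has $d$ generators. The field $F_0$ has unit rank one and contains no primitive cube root of unity, so by Shafarevich's bound a minimal presentation of $G$ has at most $d+1$ relations (\cite{Koc}, Chapter 11). They have depth at least $2$ in the Zassenhaus filtration.

For each of the at most two primes of $F_0$ above $p$, add the relation that the ninth power of a Frobenius element is trivial. These relations have depth at least $9$. Call $G'$ the resulting quotient. If $G'$ were finite, the Golod-Shafarevich inequality (\cite{Koc}, Chapter 7) would give
$$1-dt+(d+1)t^2+2t^9>0\qquad\text{for all }0<t<1.$$
At $t=2/5$ the left side is $(29-6d)/25+2(2/5)^9$, which is negative. So $G'$ is infinite.

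The extension of $F_0$ with group $G'$ is the largest unramified pro-$3$ extension in which all residue degrees above $p$ divide $9$. It is therefore Galois over $\Q$, and it is totally real. It contains finite Galois extensions $\widetilde F/\Q$ with $F_0\subset\widetilde F$, of degree $2n$ with $n$ an arbitrarily large power of $3$. Let $F$ be the fixed field of an element of order two of $\Gal(\widetilde F/\Q)$. Its degree $n$ is odd, so $\widetilde F=FF_0$, which gives (1).

Statement (2) follows from $F\subset\widetilde F$ and $\rd(\widetilde F)=d_0^{1/2}$. Finally, the local degrees of $F/\Q$ above $p$ are at most $18$. So $F$ has at least $n/18$ primes above $p$, which gives (3).
\end{proof}

\subsection{Base change}

\begin{lem}\label{basechange}
Every non-zero quotient $A/\Q$ of $J_0(N)$ is modular over every field $F$ of Lemma \ref{fields}.
\end{lem}

\begin{proof}
Choose a prime $\lambda\nmid d_0N$. There is a newform $f$ of weight $2$, trivial character and level dividing $N$ whose representation $\rho$ is a direct summand of $H^1(A_{\overline\Q},\overline\Q_\lambda)$. By \cite{Rib}, the restriction of $\rho$ to a number field is irreducible unless $f$ has complex multiplication by an imaginary quadratic subfield of it. So $\rho$ remains irreducible over the totally real field $\widetilde F$.

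The group $\Gal(\widetilde F/\Q)$ is solvable. By Langlands' cyclic base change \cite{Lgl}, the form $f$ lifts to a cuspidal representation over $\widetilde F$. This lift is invariant under $\Gal(\widetilde F/F)$, so by \cite{Lgl} again it is the base change of a cuspidal representation $\pi$ over $F$, of parallel weight $2$. The Galois representation attached to $\pi$ agrees with $\rho$ over $\widetilde F$. By irreducibility, it agrees with $\rho$ over $F$ up to the quadratic character of $\widetilde F/F$. After twisting $\pi$, the two agree over $F$. Comparing determinants shows that $\pi$ has trivial central character.

It remains to bound the conductor. Above $\lambda$, the extension $\widetilde F/F$ and the lift of $f$ are unramified, hence so is $\pi$. Let $\fp$ be a prime of $F$ above $q\neq\lambda$, with ramification index $e$. When $\rho$ is restricted from $\Q_q$ to $F_\fp$, the codimension of the inertia invariants does not increase. The Swan conductor is multiplied by at most $e$, because Herbrand's function satisfies $\psi_{F_\fp/\Q_q}(u)\leq eu$. The conductor exponent of $\pi$ at $\fp$ is thus at most $e\,\mathrm{ord}_q(N)=\mathrm{ord}_\fp(N)$.
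\end{proof}

\subsection{Relative class numbers}

We use the following results of Stark \cite{Sta}. For a number field $M\neq\Q$, put $\beta_M=1-(4\log|\Delta_M|)^{-1}$.
\begin{enumerate}
\item[(a)] The function $\zeta_M$ has at most one zero in $[\beta_M,1)$, and such a zero is simple.
\item[(b)] Let $\beta$ be this zero if it exists, and $\beta=\beta_M$ otherwise. Then $\kappa_M\geq c_1(1-\beta)$ for an absolute constant $c_1>0$.
\item[(c)] If $M/\Q$ is Galois, then a simple real zero of $\zeta_M$ in $(0,1)$ is a zero of the zeta function of a quadratic subfield of $M$.
\end{enumerate}

\begin{lem}\label{classnumber}
Let $k$ be an imaginary quadratic field of discriminant $D$. There exists $c_2=c_2(d_0,D)>0$ such that, for every field $F$ of Lemma \ref{fields}, the field $M=kF$ satisfies
$$\frac{h_M}{h_F}\geq\frac{c_2}{n\Delta_F}\Big(\frac{|D|^{1/2}}{4\pi}\Big)^n.$$
\end{lem}

\begin{proof}
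The field $\widetilde M=k\widetilde F$ is Galois over $\Q$, and it is unramified of odd degree $n$ over the biquadratic field $kF_0$. Hence $\log|\Delta_{\widetilde M}|=n\log|\Delta_{kF_0}|$, and the quadratic subfields of $\widetilde M$ are the three quadratic subfields of $kF_0$. These do not depend on $F$, and their zeta functions do not vanish near $1$. By (a) and (c), there exists $c_3=c_3(d_0,D)>0$ such that $\zeta_{\widetilde M}$ has no zero in $(1-c_3/n,1)$.

The extension $\widetilde M/M$ is quadratic, so $\zeta_{\widetilde M}/\zeta_M$ is entire, and $\zeta_M$ has no zero in this interval either. As $|\Delta_M|\leq|\Delta_{\widetilde M}|$, statement (b) gives $\kappa_M\geq c_2/n$ for some $c_2=c_2(d_0,D)>0$.

The CM field $M$ has $w_M\geq2$ roots of unity and satisfies $R_M\leq2^{n-1}R_F$. Since $k\subset M$, we also have $|\Delta_M|\geq|D|^n$. The class number formula gives
$$\frac{h_M}{h_F}=\frac{\kappa_Mw_M|\Delta_M|^{1/2}}{(2\pi)^nR_Mh_F}\geq\frac{4\kappa_M|D|^{n/2}}{(4\pi)^nh_FR_F},$$
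and we conclude with (\ref{hR}).
\end{proof}

\section{Ranks in the Hilbert class field tower}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be as in the statement and put $k=\Q(\sqrt D)$. Since $J_0(N)\neq0$ we have $N>1$. Fix a prime factor $p$ of $N$. It splits in $k$.

We first need a small inert prime. Theorem 1.1 of \cite{Pol}, which rests on Burgess' estimates, states the following. For each $\varepsilon>0$ there is $\theta>0$ such that, for every non-trivial Dirichlet character $\chi$ of large enough modulus $q$, more than $q^\theta$ primes $\ell\leq q^{1/(4\sqrt e)+\varepsilon}$ satisfy $\chi(\ell)\notin\{0,1\}$. Now $1/(4\sqrt e)<1/5$. So for large $|D|$ there is a prime $\ell\leq|D|^{1/5}$ which is inert in $k$ and does not divide $d_0$. After discarding finitely many $D$, we may thus assume that
\begin{equation}\label{large}
\gamma:=\frac{|D|^{1/2}}{16\pi\,d_0^{7/4}N^2p^2\ell^2}>1.
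\end{equation}
From now on $D$ and $\ell$ are fixed.

Let $F$ be a field of degree $n\geq3$ given by Lemma \ref{fields} for the prime $p$. Put $M=kF$ and $\fm=p\cO_F$. Then $\ell\nmid\Delta_F$, and $A$ is modular over $F$ by Lemma \ref{basechange}. We have $\cN(\fm)=p^n$ and $\Delta_F\leq d_0^{n/2}$. By Lemma \ref{classnumber}, the left side of (\ref{criterion}) divided by its right side is at least
$$\frac{c_2}{16n\,\Delta_F^{7/2}}\Big(\frac{|D|^{1/2}}{16\pi N^2p^2\ell^2}\Big)^n\geq\frac{c_2}{16n}\,\gamma^n.$$
By (\ref{large}) this exceeds $1$ for large $n$. Theorem \ref{finite} and Lemma \ref{fields} then give
\begin{equation}\label{rank}
\rank A(H_M)\geq\tau(p\cO_F)\geq2^{n/18}.
\end{equation}

Put $\widetilde M=k\widetilde F$ and $L=H_M\widetilde M$. The fields involved are arranged as follows.

\begin{center}
\begin{tikzpicture}
\node (Q) at (1.5,0) {$\Q$};
\node (K) at (0,0.9) {$K$};
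\node (B) at (0,1.9) {$kF_0$};
\node (Mt) at (0,3.2) {$\widetilde M$};
\node (L) at (0,4.4) {$L$};
\node (F) at (3,1.4) {$F$};
\node (M) at (3,2.5) {$M$};
\node (H) at (3,3.7) {$H_M$};
\draw (Q)--(K)--(B)--(Mt)--(L);
\draw (Q)--(F)--(M)--(H)--(L);
\draw (M)--(Mt);
\end{tikzpicture}
\end{center}

As $d_0$ and $D$ are coprime fundamental discriminants, $kF_0=\Q(\sqrt{d_0},\sqrt D)$ is an unramified quadratic extension of $K$. The extension $\widetilde M/kF_0$ is an unramified Galois $3$-extension, and $L/\widetilde M$ is unramified and abelian. So $L$ is reached from $K$ by a chain of unramified abelian extensions, and $L\subset K_\infty$.

In particular $\rd(M)\leq\rd(K)$, that is, $|\Delta_M|\leq(d_0|D|)^n$. By (\ref{h}) and $\zeta(2)^2<3$,
$$[L:\Q]\leq4nh_M\leq(12d_0|D|)^n.$$
Together with (\ref{rank}), this gives $\rank A(L)\geq2^{n/18}\geq[L:\Q]^\delta$. Since $[L:\Q]\geq n$ and $n$ is arbitrarily large, the theorem is proved.
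\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
By \cite{BCDT}, Theorem \ref{main} applies to $E$. The discriminants $D$ in that theorem are subject to finitely many compatible local conditions, so the fields $K=\Q(\sqrt{d_0D})$ have positive lower density. Fix one for which $E(K_\infty)$ has infinite rank.

Let $T$ be the torsion subgroup of $E(K_\infty)$. The extension $K_\infty/\Q$ is Galois, with ramification indices at most $2$. For $j\geq1$, the group $T[j]$ is stable under $\Gal(\overline\Q/\Q)$ and is isomorphic to $\Z/a\Z\times\Z/ab\Z$ for some $a,b\geq1$. By the Weil pairing, $K_\infty$ contains the $a$-th roots of unity, so $a$ divides $12$. The subgroup $aT[j]$ is cyclic of order $b$ and Galois stable, so $b\leq163$ by \cite{Maz78} and \cite{Ken}. The order of $T[j]$ is thus bounded independently of $j$, and $T$ is finite.

The freeness of $\Lambda=E(K_\infty)/T$ now follows from a known argument (see \cite{Moo}). Let $\Lambda_i$ be the saturation in $\Lambda$ of the image of $E(K_i)$. If the class of $P$ lies in $\Lambda_i$, then $\sigma P-P\in T$ for every $\sigma\in\Gal(K_\infty/K_i)$, so $(\#T)P\in E(K_i)$. Hence $\Lambda_i$ is finitely generated. Each $\Lambda_{i+1}/\Lambda_i$ is finitely generated and torsion-free, so a basis of $\Lambda_i$ extends to a basis of $\Lambda_{i+1}$. The union $\Lambda$ of the $\Lambda_i$ is therefore free of countably infinite rank, and $E(K_\infty)\simeq T\oplus\Lambda$.
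\end{proof}

\section{Conclusion}\label{conclusion}

We end by setting the construction beside the anticyclotomic one of \cite{Cor,Vat,CoVa07}. Both produce CM points with growing Galois orbits, but the growth comes from different parameters.

\medskip
\begin{center}
\begin{tabular}{lll}
 & Anticyclotomic tower & Unramified tower\\[3pt]
totally real field & fixed & of degree $n\to\infty$\\
Shimura curve & fixed & of genus $e^{O(n)}$\\
CM order & of conductor $p^j$, $j\to\infty$ & maximal\\
root discriminant & unbounded & constant\\
non-triviality from & equidistribution & zeros of $\ell$-adic integrals
\end{tabular}
\end{center}
\medskip

\begin{rem}
The last step $L/\widetilde M$ of our tower is abelian, but we do not control the prime factors of its degree. The proof therefore does not give infinite rank over an unramified pro-$p$ extension. It also says nothing about abelian varieties that have no factor parametrized by Shimura curves. We do not know whether every non-zero abelian variety over a number field has infinite rank over the maximal unramified extension of some finite extension of that field.
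\end{rem}

\end{document}
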